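\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\title{Single-point pinching and the number of singularities in rotationally symmetric Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ricci flow of rotationally symmetric metrics on $S^{n+1}$ and $S^1\times S^n$, $n\ge2$. We prove that, apart from the shrinking cylinder, no such flow pinches along an interval: the singular set has finitely many components, each shrinks to a point, and each component without a pole is a single sphere. For the flow continued through singularities, we bound the total number of singularities by the number of critical points of the radius function.
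\end{abstract}

\section{Introduction}

Consider the Ricci flow $\partial_tg=-2\Ric$ on $M=S^{n+1}$ or $M=S^1\times S^n$, $n\ge2$, with a smooth rotationally symmetric initial metric. The solution is a warped product
\begin{equation}\label{metric}
 g(t)=\vp(x,t)^2dx^2+\psi(x,t)^2g_{S^n},\qquad x\in X,
\end{equation}
where $X=[0,1]$ in the first case and $X=\R/\Z$ in the second. The radius $\psi$ is positive except at the \emph{poles} $x=0,1$ of the sphere. With $\partial_s=\vp^{-1}\partial_x$, the flow is the system
\begin{equation}\label{flow}
 \psi_t=\psi_{ss}-(n-1)\frac{1-\psi_s^2}{\psi},\qquad
 \vp_t=n\frac{\psi_{ss}}{\psi}\,\vp .
\end{equation}
The maximal existence time $T$ is finite, since $\max\psi^2$ decreases at a rate of at least $2(n-1)$. The \emph{singular set} $S$ consists of the points of $M$ that have no neighborhood in which the curvature stays bounded as $t\to T$. We ask how large $S$ can be. In particular, can a whole segment of a neck collapse at once?

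For the mean curvature flow of closed surfaces of rotation, the answer has been known since the work of Altschuler, Angenent and Giga \cite{AAG}. There are only finitely many singular points, even when the flow is continued until it disappears. The corresponding theorem on blow-up points of semilinear heat equations is due to Chen and Matano \cite{CM}.

For the Ricci flow, the question goes back to Angenent and Knopf \cite{AK1,AK2}, who constructed the first neckpinches on $S^{n+1}$. They showed that the number of necks and bumps (local minima and maxima of $\psi$) does not increase. They also proved \emph{single-point pinching}, $S=\{x_0\}\times S^n$, for a class of dumbbells. Their argument requires a reflection symmetry about the neck, sign conditions on the curvature, and bumps that do not collapse. For general neckpinches, single-point pinching is stated as an open problem by Lakzian and Munn \cite{LM}, who characterize it by a contraction property of diffusions. To our knowledge it has remained open. In dimension three, without symmetry, there are results on the size of the set of singular times \cite{KL2} and on the convergence of the time slices \cite{Li}, but they do not exclude a curve of singular points.

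We settle the question under the following hypothesis, which only removes the shrinking cylinder:
\begin{itemize}
\item[(H)] If $M=S^1\times S^n$, then $\psi(\cdot,0)$ is not constant.
\end{itemize}

\begin{theorem}\label{thm1}
Let $g(t)$, $0\le t<T$, be a maximal Ricci flow of the form \eqref{metric} satisfying {\rm(H)}. Then the diameter of $(M,g(t))$ stays bounded, $S$ has finitely many connected components, and the $g(t)$-diameter of each component tends to zero as $t\to T$. A component that contains no pole is a single sphere $\{x\}\times S^n$.
\end{theorem}

The flow has a canonical continuation past $T$, the \emph{singular Ricci flow} $\cM$. In dimension three it was constructed by Kleiner and Lott \cite{KL1} and shown to be unique by Bamler and Kleiner \cite{BK}. For rotationally symmetric metrics in all dimensions, it was constructed by Buttsworth, Hallgren and Zhang \cite{BHZ}, and uniqueness follows from \cite{Ha}. We recall its properties in Section \ref{sec-sing}.

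A time $t>0$ is \emph{regular} if the scalar curvature is bounded on all time slices near $t$, and \emph{singular} otherwise. Just before an isolated singular time, $\cM$ is a finite union of smooth flows on closed manifolds. We call each component of their singular sets a \emph{singularity} of $\cM$. Let $Z(t)$ be the number of spheres of positive radius in the time slice $\cM_t$ at which $\psi_s=0$.

\begin{theorem}\label{thm2}
Assume {\rm(H)}. Then $Z$ is finite and nonincreasing on $(0,\infty)$, and $\cM$ has finitely many singular times. For each $t>0$, the total number of singularities occurring after time $t$ is at most $Z(t)$.
\end{theorem}

\begin{remark}\label{rem}
\begin{itemize}
\item[(i)] Components of $S$ containing a pole occur for the round sphere and for the degenerate neckpinches of \cite{AIK}. Theorem \ref{thm1} says that their diameter tends to zero. They need not be single points of $M$.
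\item[(ii)] If the critical points of $\psi(\cdot,0)$ are nondegenerate, their number bounds the number of all singularities. This bound is attained by the round sphere. It is also attained by the dumbbells of \cite{AK1} with one neck and two bumps: the neck pinches, and the two remaining pieces become extinct later.
\item[(iii)] It is shown in \cite{BHZ} that the number of bumps does not increase in $\cM$, and that the curvature blows up at most like $(t^*-t)^{-2}$ before an \emph{isolated} singular time $t^*$. By Theorem \ref{thm2}, this estimate holds at every singular time.
\item[(iv)] The proof also shows that the critical points of $\psi$ stabilize as $t\to T$. Their number becomes constant, they become nondegenerate, and their arclength positions converge.
\end{itemize}
\end{remark}

The first step of the proof is in the spirit of the work of Pauthier and Pol\'a\v{c}ik \cite{PP} on the equation $u_t=u_{xx}+f(u)$ on the real line. They first use the zero number to stabilize the critical points of $u(\cdot,t)$. They then study the monotone pieces between these points through their trajectories in the phase plane and their intersections with spatially periodic steady states. Our later steps loosely resemble this analysis.

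Their reflection argument does not carry over. In \cite{PP}, as in \cite{CM,AAG}, the critical points are shown to converge by counting the zeros of $u(2\lambda-x,t)-u(x,t)$. The Ricci flow stretches arclength at a rate that depends on the solution, so this difference satisfies no local equation. We count instead the zeros of $\psi^2-2(n-1)(T-t)$, the deviation from the shrinking cylinder, after adding to it a small oscillating solution of the same linear equation. If an interval of positive length collapsed, only the oscillations would remain on it, and they would produce more zeros than the critical points allow. The use of the zero number to exclude infinitely flat singularities goes back to Herrero and Vel\'azquez \cite{HV}.

Section \ref{prelims} collects the evolution equations, the facts we need about singular Ricci flows, and the properties of the zero number. Both theorems are proved in Section \ref{proofs}. The letters $C$ and $c$ denote positive constants that may depend on the flow and change from line to line.

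\section{Preliminaries}\label{prelims}

\subsection{Evolution equations}

Put $v=\psi_s$. The sectional curvatures of radial planes and of planes tangent to the spheres, and the scalar curvature, are
\[
 K=-\frac{\psi_{ss}}{\psi},\qquad L=\frac{1-v^2}{\psi^2},\qquad R=2nK+n(n-1)L .
\]
Thus \eqref{flow} can be written as
\begin{equation}\label{psit}
 \vp_t=-nK\vp,\qquad
 \psi_t=-\bigl(K+(n-1)L\bigr)\psi=-\Bigl(\frac R{2n}+\frac{n-1}2L\Bigr)\psi .
\end{equation}
Time derivatives are always taken at fixed $x$, so $[\partial_t,\partial_s]=nK\partial_s$. Define
\[
 \cL=\partial_t-\partial_s^2-(n-2)\frac v\psi\,\partial_s .
\]
In the variables $(x,t)$, this is a linear parabolic operator with smooth coefficients wherever $\psi>0$. Direct computation gives
\begin{equation}\label{Leqs}
\begin{gathered}
 \cL\psi=\frac{v^2-(n-1)}{\psi},\qquad
 \cL\bigl(\psi^2+2(n-1)t\bigr)=0,\\
 \cL v=(n-1)\frac{(1-v^2)v}{\psi^2},
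\end{gathered}
\end{equation}
and
\[
 L_t=L_{ss}+(n+2)\frac v\psi L_s+2K^2+2(n-1)L^2
\]
(cp.\ \cite{AK1}). The function $L$ is smooth across the poles, where $vL_s/\psi$ takes the value $L_{ss}$. By the maximum principle, a smooth flow on a closed manifold therefore satisfies
\begin{equation}\label{lower}
 L\ge-C,\qquad R\ge -C .
\end{equation}

\subsection{Singular Ricci flows}\label{sec-sing}

A Ricci flow spacetime \cite{KL1} is a manifold $\cM$ with a time function, a vector field $\partial_t$ along which time increases at unit rate, and metrics on the time slices $\cM_t$ whose Lie derivative along $\partial_t$ is $-2\Ric$. Its boundary is the initial slice $\cM_0=(M,g(0))$. In our case $O(n+1)$ acts on $\cM$ and preserves these structures. Each component of a slice is a possibly incomplete warped product of the form \eqref{metric}. The radius $\psi$ is continuous on $\cM$ and vanishes exactly at the fixed points, which we again call poles.

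The spacetime given by \cite[Theorem 1.1]{BHZ} has the following properties for each $\tau<\infty$. We use no others.
\begin{itemize}
\item[(S1)] On $\cM_{\le\tau}$, the function $R$ is bounded below and its sublevel sets are compact.
\item[(S2)] If $p_j\in\cM_{\le\tau}$ and $R(p_j)\to\infty$, then a subsequence of the time slices, based at $p_j$ and scaled so that $R(p_j)=1$, converges smoothly to a complete manifold with nonnegative curvature operator and zero asymptotic volume ratio.
\end{itemize}
Property (S1) is the completeness condition of \cite{KL1}. Property (S2) follows from the canonical neighborhood property, which holds with arbitrary precision, together with the compactness of $\kappa$-solutions and the vanishing of their asymptotic volume ratio \cite[Section 11]{Pe}.

By (S1), over an interval of regular times $\cM$ is a finite union of smooth flows on closed manifolds. Before the first singular time it is the flow $g(t)$ of Theorem \ref{thm1}.

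\begin{lemma}\label{apriori}
For each $\tau<\infty$ there is $C$ such that on $\cM_{\le\tau}$, away from the poles,
\[
 \psi+|v|+\psi^2|\Rm|+|(\psi^2)_t|\le C,\qquad \psi_t\le C\psi .
\]
In particular, $\{\psi\ge\delta\}\cap\cM_{\le\tau}$ is compact for each $\delta>0$.
\end{lemma}

\begin{proof}
By (S1), the estimates hold on every set $\{R\le A\}$. If $A$ is large, (S2) gives $|\Rm|\le CR$ and $L\ge-R/(n(n-1))$ on $\{R>A\}$. Hence $\psi_t\le0$ there, by \eqref{psit}. It remains to bound $\psi^2R$ on $\{R>A\}$. The other estimates then follow from $v^2=1-\psi^2L$ and \eqref{psit}.

Suppose that $\psi^2R\to\infty$ along a sequence $p_j$. Then $R(p_j)\to\infty$. Scale so that $R(p_j)=1$; now $\psi(p_j)\to\infty$. Along the radial geodesic through $p_j$, the function $f=\psi/\psi(p_j)$ satisfies
\[
 f''=-Kf,\qquad (f'/f)^2=\psi^{-2}-L,\qquad f(0)=1 .
\]
By (S2), on bounded intervals $K$ and $K_s$ are bounded and $L\ge-o(1)$. Therefore $f'(0)\to0$, and $f$ stays in $[1/2,2]$ on a fixed interval around $0$. On this interval $f'\to0$ uniformly. Since $K_s$ is bounded, the first equation gives $K(p_j)\to0$. Also $L(p_j)\le\psi(p_j)^{-2}\to0$. This contradicts $R(p_j)=1$.
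\end{proof}

\begin{lemma}\label{slope}
If $p_j\in\cM_{\le\tau}$ and $R(p_j)\to\infty$, then for each $r>0$ the infimum of $|v|$ over the ball $B(p_j,r)$ in the time slice of $p_j$ tends to zero.
\end{lemma}

\begin{proof}
Otherwise $|v|\ge c$ on these balls along a subsequence. Scale so that $R(p_j)=1$. Then $\psi(p_j)\le C$ by Lemma \ref{apriori}, and $|v|\ge c$ on balls whose radii tend to infinity. Moving radially in the direction of decreasing $\psi$, we reach a pole within distance $C/c$. At distance $s$ from this pole we have $\psi\ge cs$. The limit in (S2) therefore has Euclidean volume growth, a contradiction.
\end{proof}

Since $\psi_t\le C\psi$, the backward integral curve of $\partial_t$ through a point with $\psi>0$ stays in a compact set $\{\psi\ge\delta\}$. Hence it reaches $\cM_0$. We use these curves to identify $\{\psi>0\}\subset\cM$ with $Q\times S^n$, where $Q$ is relatively open in $X\times[0,\infty)$. The slices $Q_t$ decrease with $t$, and $(\vp,\psi)$ is a smooth positive solution of \eqref{flow} on $Q$. By Lemma \ref{apriori}, setting $\psi=0$ outside $Q$ gives a continuous function on $X\times[0,\infty)$. The number $Z(t)$ is the number of zeros of $v(\cdot,t)$ in $Q_t$.

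\subsection{The zero number}

We use the Sturm theorem in the following form \cite{An}.

\begin{lemma}\label{sturm}
Let $w$ be a smooth solution of $w_t=a_2w_{xx}+a_1w_x+a_0w$ on $J\times[t_1,t_2]$, with smooth coefficients and $a_2>0$. Assume that $J$ is a compact interval at whose endpoints $w$ never vanishes, or that $J$ is a circle and $w\not\equiv0$. Let $z(t)$ be the number of zeros of $w(\cdot,t)$ in $J$. Then:
\begin{itemize}
\item[(i)] $z$ is nonincreasing on $[t_1,t_2]$ and finite on $(t_1,t_2]$;
\item[(ii)] if $w(\cdot,t_*)$ has a multiple zero and $t_1<t<t_*<t_2$, then $z(t)>z(t_*)$.
\end{itemize}
\end{lemma}

By \eqref{Leqs}, the lemma applies to $v$ and to $\psi^2+2(n-1)t-\text{const}$ on rectangles in $Q$ that satisfy its boundary condition.

\section{Proof of the main results}\label{proofs}

Hypothesis (H) is in force from now on.

\subsection{Stabilization of the critical points}

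The slices $Q_t$ are not compact, and we know nothing about the sign of $v$ near their ends. What makes counting possible is that a critical point, followed backward in time, cannot approach the set $\{\psi=0\}$.

\begin{prop}\label{crit}
The function $Z$ is finite and nonincreasing on $(0,\infty)$. Suppose that $Z\equiv N$ on a bounded open interval $I$ with right endpoint $t^*$. Then the zeros of $v$ at times in $I$ are simple and form $N$ smooth curves $\eta_1(t),\dots,\eta_N(t)$. Each radius $\psi(\eta_i(t),t)$ has a limit as $t\nearrow t^*$, and at least $Z(t^*)$ of these limits are positive.
\end{prop}

\begin{proof}
For $t>0$, the zeros of $v(\cdot,t)$ are isolated in $Q_t$. If $Q_t$ is the whole circle, this follows from (H) and Lemma \ref{sturm}. Otherwise each component of $Q_t$ is an interval, and $\psi$ tends to zero at its endpoints. Thus $v\ne0$ at some points arbitrarily close to each endpoint, and Lemma \ref{sturm} applies between such points on a short time interval. For small $t>0$ the flow is smooth and $|v|=1$ at the poles, so $Z(t)<\infty$.

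Let $(x_1,t_1)\in Q$ be a zero of $v$, with $t_1>0$. Choose a small closed interval $J$ around $x_1$ containing no other zero of $v(\cdot,t_1)$. Lemma \ref{sturm} gives the following local picture.
\begin{itemize}
\item[(a)] For $t>t_1$ close to $t_1$, there is at most one zero in $J$.
\item[(b)] For $t<t_1$ close to $t_1$, the number of zeros in $J$ is a constant, which is at least $1$, and at least $2$ if $x_1$ is a multiple zero. These zeros are simple and form smooth curves converging to $x_1$ as $t\nearrow t_1$.
\end{itemize}
Along a smooth curve of zeros $\eta(t)$, Lemma \ref{apriori} gives
\begin{equation}\label{radius}
 \frac d{dt}\psi(\eta(t),t)=\psi_t(\eta(t),t)\le C\psi(\eta(t),t).
\end{equation}
By (b), every zero can thus be continued backward as a continuous curve of zeros along which $e^{-Ct}\psi$ is nonincreasing in $t$. Such a curve stays in a compact subset of $Q$. If it is defined on $(t',t_1]$ with $t'>0$, its accumulation points at time $t'$ form a connected set of zeros, hence a single point, and (b) extends it further. So it extends to all of $(0,t_1]$. By (a), two such curves that are distinct at some time are distinct at all earlier times.

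It follows that $Z(t)\ge Z(t_1)$ for $0<t<t_1$, so $Z$ is finite and nonincreasing. The inequality is strict if $v(\cdot,t_1)$ has a multiple zero. If $Z\equiv N$ on $I$, all zeros are therefore simple, and the implicit function theorem gives the curves $\eta_i$. Their radii have limits by \eqref{radius}. The backward continuations of the $Z(t^*)$ zeros at time $t^*$ are distinct curves among the $\eta_i$, and their limiting radii are positive.
\end{proof}

\subsection{No singularity without the loss of a critical point}

Consider the trajectory of $x\mapsto(\psi,v)$ in the phase plane. The next lemma says that if this trajectory avoids the axis $v=0$ near the origin during some time interval, then it stays away from the origin at the later times of that interval. Subsolutions for $v$ of a different kind were used in \cite[Section 10]{AK1}.

\begin{lemma}\label{gradient}
Let $0<t_1<t_1'<t_2$ and $\delta>0$. Assume that $v\ne0$ on
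\[
 D=\{(x,t):0<\psi(x,t)\le\delta,\ t_1\le t\le t_2\}.
\]
Then $|v|$ has a positive lower bound on $D\cap\{t\ge t_1'\}$.
\end{lemma}

\begin{proof}
Fix $\rho\in(0,\delta)$ with $\rho^2\le(n-1)(t_1'-t_1)$, and put
\[
 k=\psi^2+2(n-1)(t-t_1)-\rho^2 .
\]
Choose $\theta>0$ so small that $\theta k\le1/2$ on $D$, and $\theta k<|v|$ on the compact subset of $D$ where either $\psi=\delta$, or $t=t_1$ and $\psi\ge\rho$. For $\e\in(0,\rho)$, consider
\[
 B=\theta k\Bigl(1-\frac\e\psi\Bigr)
 \quad\text{on the compact set } D_\e=D\cap\{\psi\ge\e\}.
\]
We have $B<|v|$ at the points of $D_\e$ where $\psi=\e$, $\psi=\delta$, or $t=t_1$; note that $k<0$ if $t=t_1$ and $\psi<\rho$. By \eqref{Leqs},
\[
 \cL B=\theta\e\Bigl(k\,\frac{3v^2-(n-1)}{\psi^3}-\frac{4v^2}{\psi}\Bigr).
\]
If the inequality $B<|v|$ failed in $D_\e$, then at a first point of contact we would have $\cL(|v|-B)\le0$. But at that point $0<|v|=B\le1/2$. Hence $k>0$ and $\cL B<0$, while $\cL|v|>0$ by \eqref{Leqs}. This is a contradiction. Letting $\e\to0$, we obtain $|v|\ge\theta k\ge\theta\rho^2$ for $t\ge t_1'$.
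\end{proof}

\begin{cor}\label{regular}
If $Z$ is constant near a time $t_*>0$, then $t_*$ is regular. Consequently, $\cM$ has finitely many singular times.
\end{cor}

\begin{proof}
Let $Z$ be constant near $[t_1,t_2]$, with $t_1<t_1'<t_*<t_2$. On $[t_1,t_2]$, the curves $\eta_i$ stay in $\{\psi\ge2\delta\}$ for some $\delta>0$. By Lemma \ref{gradient}, $|v|\ge c$ wherever $0<\psi\le\delta$ and $t_1'\le t\le t_2$.

Suppose that $R(p_j)\to\infty$ for points $p_j$ with times in $[t_1',t_2]$. By Lemma \ref{apriori}, $\psi(p_j)\to0$, and for a fixed small $r$ the balls $B(p_j,r)$ eventually lie in $\{\psi\le\delta\}$. This contradicts Lemma \ref{slope}. Thus $t_*$ is regular.

Finally, all small times are regular, and for each $t>0$ the function $Z$ has finitely many jumps in $[t,\infty)$.
\end{proof}

\subsection{The collapsed set at a singular time}\label{sec-collapsed}

We now study the smooth flow on $[0,T)$. By Proposition \ref{crit}, there is $t_0<T$ such that $Z\equiv N$ on a time interval containing $[t_0,T)$. Let $\eta_1,\dots,\eta_N$ be the curves of critical points. Define
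\[
 \Sigma=\{x\in X:\psi(x,T)=0\},\qquad d_t(x,y)=\int_x^y\vp(x',t)\,dx'\quad(x\le y).
\]
If $X$ is a circle, intervals are understood as arcs, with $y\le x+1$.

Points outside $\Sigma$ belong to $Q_T$ and are not singular. Points of $\Sigma$ other than the poles are singular, by \eqref{psit}. So the components of $S$ correspond to the components of $\Sigma$, except that a pole isolated in $\Sigma$ may be nonsingular.

We call a compact interval $J$ \emph{thick} if $\psi\ge c\sqrt{T-t}$ on $J\times[t_0,T)$ for some $c>0$. Statements (i) and (ii) below are essentially contained in \cite{AK1} and \cite[Lemma 2]{AK2}.

\begin{lemma}\label{dist}
The following statements hold.
\begin{itemize}
\item[(i)] $\psi(\eta_i(t),t)\ge c\sqrt{T-t}$ for all $i$ and $t\in[t_0,T)$.
\item[(ii)] If $J$ is thick, then $|\partial_td_t(x,y)|\le C/\sqrt{T-t}$ for all $[x,y]\subset J$.
\item[(iii)] As $t\to T$, the functions $d_t$ converge uniformly to a continuous function $d_T$.
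\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{psit} and \eqref{lower},
\begin{equation}\label{decay}
 \psi_t\le C\psi-\frac{n-1}2\,\psi L .
\end{equation}
At a critical point $L=\psi^{-2}$, so $(\psi^2)'\le C\psi^2-(n-1)$ along $\eta_i$. Integration from $t$ to $T$ gives (i).

Next, we have
\begin{equation}\label{dprime}
 \partial_td_t(x,y)=n\int_x^y\frac{v_s}\psi\,ds
 =n\Bigl[\frac v\psi\Bigr]_x^y+n\int_x^y\frac{v^2}{\psi^2}\,ds
\end{equation}
if $[x,y]$ contains no pole. As $v$ is bounded, the last integral is at most $C$ times the total variation of $1/\psi$ on $[x,y]$. This variation is at most $(N+1)/\min_{[x,y]}\psi$, and (ii) follows.

For (iii), split an arbitrary interval $[x,y]$ at the critical points. On a piece $[p,q]$ on which $v$ has the sign $e\in\{\pm1\}$,
\[
 \int_p^q\frac{v_s}\psi\,ds=\Bigl[\frac{v-e}\psi\Bigr]_p^q+\int_p^q\frac{v^2-|v|}{\psi^2}\,ds .
\]
The last integrand is at most $\max(-L,0)\le C$. The boundary term vanishes at a pole, and by (i) it is $O((T-t)^{-1/2})$ at a critical point. At the endpoints $x$ and $y$ we use \eqref{lower} and \eqref{decay}:
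\[
 \frac{|v-e|}{\psi}\le\psi|L|\le\psi L+C\le C-\frac2{n-1}\,\psi_t .
\]
Therefore the nonnegative function
\[
 F(t)=d_t(x,y)+\frac{2n}{n-1}\bigl(\psi(x,t)+\psi(y,t)\bigr)
\]
satisfies $F'\le CF+C/\sqrt{T-t}$, with $C$ independent of $x$ and $y$. Thus $F$ is bounded, $F'\le C/\sqrt{T-t}$, and $F$ has a limit at $T$.

By Lemma \ref{apriori}, $|\psi(\cdot,t)-\psi(\cdot,T)|\le C\sqrt{T-t}$. Hence $d_T=\lim d_t$ exists pointwise, and
\[
 d_T(x,y)\le d_t(x,y)+C\sqrt{T-t}\qquad(t_0\le t<T).
\]
Choosing first $t$ close to $T$ and then $y$ close to $x$, we see that $d_T(0,\cdot)$ is continuous. The monotone functions $d_t(0,\cdot)$ converge pointwise to a continuous function, so they converge uniformly.
\end{proof}

The main step is the following result.

\begin{prop}\label{key}
If $[a,b]\subset\Sigma$, then $d_T(a,b)=0$.
\end{prop}

We first derive Theorem \ref{thm1} from it. The proposition is proved in Section \ref{sec-key}.

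\begin{proof}[Proof of Theorem \ref{thm1}]
The part of $M$ over $[x,y]$ has diameter at most $d_t(x,y)+\pi\max_{[x,y]}\psi$. Hence the diameter of $M$ is bounded, by Lemmas \ref{apriori} and \ref{dist}. If $\Sigma$ has $m$ or more components, then $\psi(\cdot,t)$ has at least $m-1$ local maxima for $t$ close to $T$. So $\Sigma$ has finitely many components, and by Proposition \ref{key} their diameters tend to zero.

If $X$ is a circle, its length is nondecreasing by \eqref{dprime}, so $\Sigma\ne X$. Each component $\Gamma$ of $\Sigma$ is thus of one of the following types:
\begin{itemize}
\item[(C1)] $\Gamma=[a,b]\ne X$ contains no pole;
\item[(C2)] $\Gamma$ contains exactly one pole;
\item[(C3)] $\Gamma=X=[0,1]$.
\end{itemize}
It remains to show that $a=b$ in the case (C1).

Choose $a'<a$ and $b'>b$ close to $\Gamma$ and outside $\Sigma$. The minimum of $\psi(\cdot,t)$ on $[a',b']$ is attained at an endpoint or at a critical point. So $[a',b']$ is thick, by Lemma \ref{dist}(i). Also, $d_T(a',a)$ and $d_T(b,b')$ are positive, since $\vp(\cdot,T)>0$ near $a'$ and $b'$. We claim that
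\begin{equation}\label{Ksmall}
 \limsup_{t\to T}\ (T-t)\max_{[a,b]}K(\cdot,t)\le0 .
\end{equation}

Suppose instead that $K(x_j,t_j)\ge c/(T-t_j)$, with $x_j\in[a,b]$ and $t_j\to T$. By (S1) and (S2), $R(x_j,t_j)\ge c/(T-t_j)$ for large $j$. By thickness and Lemma \ref{apriori}, $R(x_j,t_j)\le C/(T-t_j)$. Scale so that $R(x_j,t_j)=1$. Then $\psi(x_j)$ and $K(x_j)$ lie between positive constants, and the distances from $x_j$ to $a'$ and $b'$ tend to infinity.

Regard $\psi$ and $K$ as functions of the arclength from $x_j$. By (S2), along a subsequence they converge locally uniformly on $\R$ to nonnegative functions with
\[
 \psi_\infty''=-K_\infty\psi_\infty,\qquad K_\infty(0)\psi_\infty(0)>0.
\]
This is impossible, because a nonnegative concave function on $\R$ is constant. The claim is proved.

By \eqref{Ksmall} and \eqref{psit}, $\vp_t\ge-\vp/(4(T-t))$ on $[a,b]$ for $t$ close to $T$. If $a<b$, this gives $d_t(a,b)\ge c(T-t)^{1/4}$. On the other hand, Proposition \ref{key} and Lemma \ref{dist}(ii) give $d_t(a,b)\le C(T-t)^{1/2}$. Hence $a=b$.
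\end{proof}

We can now also justify Remark \ref{rem}(iv). The accumulation points of $\eta_i(t)$ as $t\to T$ form a connected set. If the limiting radius is positive, this set consists of zeros of $v(\cdot,T)$ in $Q_T$, so it is a single point. Otherwise we call $\eta_i$ \emph{collapsing}, and the set lies in one component of $\Sigma$. In both cases the arclength position of $\eta_i(t)$ converges, by Lemma \ref{dist}(iii) and Proposition \ref{key}.

\subsection{Intersections with the shrinking cylinder}\label{sec-key}

To prove Proposition \ref{key}, we need to know that a collapsing interval of positive length cannot be much thinner than the cylinder that vanishes at time $T$. Near a pole, this does not follow from Lemma \ref{dist}(i).

\begin{lemma}\label{average}
If $[x,y]\subset\Sigma$ and $d_T(x,y)>0$, then $\max_{[x,y]}\psi(\cdot,t)^2\ge T-t$ for $t$ close to $T$.
\end{lemma}

\begin{proof}
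Let $A(t)=\int_x^y\psi^2\,ds$. By \eqref{flow} and integration by parts,
\[
 A'(t)=(n+2)\bigl[\psi v\bigr]_x^y+(n-4)\int_x^yv^2\,ds-2(n-1)\,d_t(x,y).
\]
Since $v$ is bounded and has at most $N$ zeros, the first two terms are bounded by $C\max_{[x,y]}\psi$, which tends to zero. Thus $A'\to-2(n-1)d_T(x,y)$ and $A\to0$ as $t\to T$. Consequently,
\[
 \frac{A(t)}{d_t(x,y)\,(T-t)}\to2(n-1)>1 ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $d_T(a,b)>0$. By the continuity of $d_T$, there are $a<a'<b'<b$ such that $d_T(a,a')$, $d_T(a',b')$ and $d_T(b',b)$ are all positive. For $t$ close to $T$, Lemma \ref{average} gives a point in each of $[a,a']$ and $[b',b]$ at which $\psi^2\ge T-t$. Between these two points, the minimum of $\psi$ is attained at one of them or at a critical point. By Lemma \ref{dist}(i), the interval $J=[a',b']$ is thick.

On $J$, put $\sigma(x,t)=d_t(a',x)$. Then $\sigma_s=1$, and by thickness and Lemma \ref{dist}(ii),
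\begin{equation}\label{Lsigma}
 |\cL\sigma|=\Bigl|\sigma_t-(n-2)\frac v\psi\Bigr|\le\frac{C_1}{\sqrt{T-t}}
 \qquad(x\in J,\ t_0\le t<T).
\end{equation}
Let
\[
 H=\psi^2-2(n-1)(T-t).
\]
By \eqref{Leqs}, $\cL H=0$. Moreover, $H\to0$ uniformly on $J$ as $t\to T$, and $H<0$ at the poles. We construct a solution of $\cL U=0$, close to $H$, whose zero number increases.

\emph{Step 1: choice of the parameters.} Put $m=N+2$. Fix $r>0$ with $(4m+4)r<d_T(a',b')$, and let $\sigma_i=(4i+2)r$ for $i=0,\dots,m$. Choose $t_1\in(t_0,T)$ so close to $T$ that $d_t(a',b')>(4m+4)r$ for $t\ge t_1$, and
\begin{equation}\label{t1}
 2(T-t_1)+4rC_1\sqrt{T-t_1}\le\frac{r^2}4 .
\end{equation}
For $t\ge t_1$, the sets
\[
 J_i(t)=\{x\in J:|\sigma(x,t)-\sigma_i|\le r\}
\]
are disjoint intervals in the interior of $J$. Let $G_1$ be a smooth function supported in the interior of $J$, with $|G_1|\le1$ and $G_1=(-1)^i$ on $J_i(t_1)$.

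Away from the poles, $H(\cdot,t_1)$ has exactly $N$ critical points, and by Proposition \ref{crit} they are nondegenerate. We can therefore fix $\e>0$ so small that $H(\cdot,t_1)+\e G_1$ also has exactly $N$ critical points there. By Rolle's theorem,
\begin{equation}\label{few}
 H(\cdot,t_1)+\e G_1\ \text{ has at most $N+1$ zeros.}
\end{equation}
Having fixed $\e$, choose $t_2\in(t_1,T)$ such that
\begin{equation}\label{Hsmall}
 |H(\cdot,t_2)|<\frac\e2\quad\text{on }J .
\end{equation}

\emph{Step 2: an oscillating solution.} If $X$ is a circle, let $G$ solve $\cL G=0$ on $X\times[t_1,t_2]$ with $G(\cdot,t_1)=G_1$. If $X=[0,1]$, choose $\alpha,\beta\in(0,1)$ so close to the poles that $J\subset(\alpha,\beta)$ and $H<0$ on $\{\alpha,\beta\}\times[t_1,t_2]$. In this case let $G$ solve the same problem on $[\alpha,\beta]\times[t_1,t_2]$, with $G=0$ at $\alpha$ and $\beta$. In both cases $G$ is smooth, and $|G|\le1$ by the maximum principle.

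On the region $\{(x,t):x\in J_i(t),\ t_1\le t\le t_2\}$, consider
\[
 W=\frac2{r^2}\Bigl((\sigma-\sigma_i)^2+2(t-t_1)+4rC_1\bigl(\sqrt{T-t_1}-\sqrt{T-t}\,\bigr)\Bigr).
\]
By \eqref{Lsigma},
\[
 \cL(\sigma-\sigma_i)^2=2(\sigma-\sigma_i)\cL\sigma-2\ge-\frac{2rC_1}{\sqrt{T-t}}-2,
\]
so $\cL W\ge0$. The function $1-(-1)^iG$ is annihilated by $\cL$. It vanishes at $t=t_1$, where $W\ge0$. It is at most $2$ on the lateral boundary, where $W\ge2$. By the maximum principle, $1-(-1)^iG\le W$ in the whole region. Let $x_i\in J$ be the point with $\sigma(x_i,t_2)=\sigma_i$. By \eqref{t1}, $W(x_i,t_2)\le1/2$, and hence
\begin{equation}\label{Gsign}
 (-1)^iG(x_i,t_2)\ge\frac12\qquad(i=0,\dots,m).
\end{equation}

\emph{Step 3: the contradiction.} The function $U=H+\e G$ solves $\cL U=0$. If $X=[0,1]$, it is negative at $\alpha$ and $\beta$. By \eqref{few} and Lemma \ref{sturm}(i), $U(\cdot,t_2)$ has at most $N+1$ zeros. By \eqref{Hsmall} and \eqref{Gsign}, however, $U(\cdot,t_2)$ alternates in sign at $x_0<\dots<x_m$, so it has at least $m=N+2$ zeros. This contradiction proves the proposition.
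\end{proof}

\subsection{Counting the singularities}

We keep the setting of Section \ref{sec-collapsed}.

\begin{lemma}\label{absorb}
If a component $\Gamma$ of $\Sigma$ contains a singular point, then some collapsing curve $\eta_i$ accumulates in $\Gamma$. Consequently, $S$ has at most $N-Z(T)$ components.
\end{lemma}

\begin{proof}
In the case (C1), every neighborhood of $\Gamma$ contains a local minimum of $\psi(\cdot,t)$ for $t$ close to $T$, so some $\eta_i$ accumulates in $\Gamma$. In the case (C3), every $\eta_i$ does, and $N\ge1$.

In the case (C2), we may assume that $\Gamma=[0,a]$ with $0\le a<1$. Suppose that no $\eta_i$ accumulates in $\Gamma$. Then there are $b>a$ and $t_1<T$ such that $v>0$ on $[0,b]\times[t_1,T)$. Since the zeros of $v(\cdot,T)$ are isolated in $Q_T$, we can choose $b\in Q_T$ with $v(b,T)>0$. Then $v$ has a positive lower bound at $x=b$ and at $t=t_1$, and $v=1$ at $x=0$. By \eqref{Leqs}, $\cL v>0$ wherever $0<v<1$. The minimum principle gives $v\ge c$ on $[0,b]\times[t_1,T)$.

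As $\Gamma$ contains a singular point, there are points $p_j$ approaching $\Gamma$, at times tending to $T$, with $R(p_j)\to\infty$. Their distance from the sphere $x=b$ is bounded below, since $d_T(a,b)>0$. This contradicts Lemma \ref{slope}.

A curve that accumulates in $\Sigma$ is collapsing, and it accumulates in only one component of $\Sigma$. By Proposition \ref{crit}, at most $N-Z(T)$ curves are collapsing. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The statements about $Z$ and about the singular times are contained in Proposition \ref{crit} and Corollary \ref{regular}.

Let $t^*$ be a singular time. Just before $t^*$, the spacetime is a finite union of smooth flows. Each of them is a rotationally symmetric flow on a sphere, or else it is the original flow on $S^1\times S^n$. The part of $\cM$ that evolves from any one of them again satisfies (S1) and (S2). So Lemma \ref{absorb} applies to each flow that becomes singular at $t^*$, while the other flows gain no critical points. Adding up, we find that the number of singularities at time $t^*$ is at most
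\[
 \lim_{t'\nearrow t^*}Z(t')-Z(t^*).
\]
Since $Z$ is nonnegative and nonincreasing, the sum of these numbers over all singular times $t^*>t$ is at most $Z(t)$.
\end{proof}

\end{document}
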